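\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\let\Re\relax
\let\Im\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\diff}{\,\mathrm d}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\par\medskip\noindent\textit{Step #1: #2. --- }}

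\title{The exact decay exponent of smoothly damped waves on flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the damped wave equation on the torus $\T^d$, in any dimension. We determine the optimal exponent of polynomial decay for every smooth damping: it equals $1+2/m$, where $m$ is the largest order to which the damping vanishes along a whole geodesic. Nothing is assumed on the zero set of the damping, nor on its behaviour near that set. When the damping is real-analytic, the rate $t^{-1-2/m}$ is attained. We also prove that every nonzero damping of class $C^\beta$ gives all exponents smaller than $(\beta+2)/(\beta+4)$. The proofs use the thickness of the damping at all scales, together with an uncertainty principle: a nonzero tempered solution of the free Schr\"odinger equation cannot be supported in algebraic hypersurfaces at $d+1$ different times.
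\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
This paper concerns the long-time behaviour of the damped wave equation
\begin{equation}\label{eq-wave}\tag{$W_b$}
\begin{cases}
\partial_t^2v-\Delta v+b(x)\partial_tv=0,\quad (t,x)\in\R_+^*\times\T^d,\\
(v,\partial_tv)(0,\cdot)=(v_0,v_1)\in H^2(\T^d)\times H^1(\T^d).
\end{cases}
\end{equation}
Here $\T^d=(\R/2\pi\Z)^d$, and the \emph{damping} $b$ is a continuous nonnegative function which is not identically zero. Our goal is to read off from $b$ the speed at which the solutions lose their energy.

\begin{definition}
Let $\alpha>0$. The equation \eqref{eq-wave} is \emph{stable at rate $t^{-\alpha}$} if there is $C>0$ such that all its solutions satisfy
\[
\forall t>0,\quad \|\nabla v(t)\|_{L^2}+\|\partial_tv(t)\|_{L^2}\le Ct^{-\alpha}\big(\|v_0\|_{H^2}+\|v_1\|_{H^1}\big).
\]
The \emph{decay exponent} $\alpha(b)$ is the supremum of these numbers $\alpha$.
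\end{definition}

The decay is exponential when every geodesic meets $\{b>0\}$ \cite{RT}. Anantharaman and L\'eautaud \cite{AL} proved that $\alpha(b)\ge1/2$ in all cases, and that $\alpha(b)\le1$ when some geodesic avoids the support of $b$. Beyond these bounds, the exponent has been studied for dampings with a prescribed structure.

When some geodesic avoids the support, exponents close to $1$ were obtained on $\T^2$ for regular dampings satisfying bounds such as $|\nabla b|\le Cb^{1-\varepsilon}$ \cite{BH,AL,K25}. The exponent is $(\beta+2)/(\beta+3)$ for a damping on a strip that grows like the power $\beta$ of the distance to the edge \cite{K19,DK}; other shapes are treated in \cite{Sun,DKP}. For a general smooth damping on a strip, depending on one variable, the bound of \cite{K22} is $\alpha(b)\ge4/5$.

When $b$ only vanishes on a thin set, the exponent can exceed $1$. L\'eautaud and Lerner \cite{LL} found the sharp rate $t^{-1-2/m}$ when the undamped geodesics fill a subtorus near which $b$ behaves like the power $m$ of the distance; see \cite{BZ} for product manifolds and \cite{K25,DKP} for extensions on $\T^2$. These results assume matching upper and lower bounds on $b$. They do not cover, for instance, $b=\sin^2x_1\sin^2x_2$ on $\T^3$.

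The upper bounds are there for a reason: a strong damping can reflect waves instead of absorbing them, so that increasing $b$ may slow the decay down. This lack of monotonicity is pointed out in \cite{AL} as a main difficulty. That article asks for a precise link between the vanishing of $b$ and the decay rate, already for dampings of one variable, and for the behaviour of general smooth dampings when $d\ge3$ \cite[open questions 2 and 5]{AL}. We compute here $\alpha(b)$ for every smooth $b$ and every $d$.

\subsection{Main results}
For $b$ smooth, let $\ord_xb$ be the smallest length of a multi-index $\nu$ with $\partial^\nu b(x)\ne0$, or $\infty$ if there is none. We set
\[
m(b)=\sup_{\Gamma}\,\min_{x\in\Gamma}\,\ord_xb,
\]
where $\Gamma$ runs over the complete geodesics of $\T^d$. As $b\ge0$, this number is even or infinite. The geometric control condition of \cite{RT} reads $m(b)=0$.

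\begin{theorem}\label{thm-main}
For every damping $b\in C^\infty(\T^d)$,
\[
\alpha(b)=1+\frac2{m(b)}\in\Big\{\infty,\,2,\,\frac32,\,\frac43,\dots,\,1\Big\}.
\]
If $b$ is real-analytic and $m(b)>0$, then $m(b)$ is finite and \eqref{eq-wave} is stable at rate $t^{-1-2/m(b)}$.
\end{theorem}

The next definition is modelled on one of Alphonse and Koenig \cite{AK}. To control weakly dissipative heat equations, they ask the control set to have density $\gamma(r)$ at \emph{every} small scale $r$, and they apply an uncertainty principle to each frequency at the scale that matches it. For waves, balls have to be replaced by tubes.

\begin{definition}\label{def-thick}
Let $\gamma\colon(0,r_0]\to(0,+\infty)$. A function $b\ge0$ on $\R^d$ or $\T^d$ is \emph{$\gamma$-thick along lines} if there is $L>0$ such that, for all $r\in(0,r_0]$, all points $x$ and all unit vectors $\theta$,
\[
\int_0^L\frac1{|B(0,r)|}\int_{B(0,r)}b(x+s\theta+y)\diff y\diff s\ge\gamma(r).
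\]
\end{definition}

For constant $\gamma$, averages of this kind were introduced by Burq and G\'erard \cite{BG}. We write $C^\beta$ for the functions whose derivatives are bounded up to the order $n=\lceil\beta\rceil-1$, those of order $n$ being uniformly H\"older continuous with exponent $\beta-n\in(0,1]$. Theorem~\ref{thm-main} will follow from a sufficient and a necessary condition.

\begin{theorem}\label{thm-suff}
Let $\beta>0$ and let $b\in C^\beta(\T^d)$ be a damping.
\begin{enumerate}
\item If $b$ is $cr^m$-thick along lines for some $c>0$ and $0<m<\beta$, then $\alpha(b)\ge1+2/m$.
\item If moreover $b$ is real-analytic, then \eqref{eq-wave} is stable at rate $t^{-1-2/m}$.
\item With no thickness assumption, $\alpha(b)\ge(\beta+2)/(\beta+4)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm-nec}
Let $b\in C^\infty(\T^d)$ be a damping and let $m\ge1$ be an integer. If $m(b)\ge m$, then $\alpha(b)\le1+2/m$.
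\end{theorem}

\begin{remark}\hspace{0pt}
\begin{itemize}
\item Among smooth dampings the exponent is therefore monotone: $b_1\le b_2$ implies $\alpha(b_1)\le\alpha(b_2)$.
\item Two points are not settled here. We do not know whether the rate $t^{-1-2/m(b)}$ is attained for every smooth $b$ with $0<m(b)<\infty$. We also do not claim that Theorem~\ref{thm-suff}(3) is sharp; by \cite{K19}, its exponent cannot be raised above $(\beta+2)/(\beta+3)$ when $d\geq2$.
\item The proof of Theorem~\ref{thm-suff}(1) does not use periodicity. Its version on $\R^d$ is in the appendix.
\end{itemize}
\end{remark}

\begin{remark}
The main work is to rule out reflection. We compare a quasimode with its free Schr\"odinger evolution, and we examine each time scale $\tau$ at the matching spatial scale $\sqrt\tau$. At that scale $b$ is close to a polynomial, so it is comparable to its local maximum outside a thin neighbourhood of an algebraic hypersurface. A wave can hide in such a neighbourhood at $d$ different times, but not at $d+1$ (Theorem~\ref{thm-up}). This statement plays the part of Kovrijkine's inequality in \cite{AK}. Its proof uses H\"ormander's localizations at infinity \cite{H2}, in an induction similar in spirit to that of Helffer and Nourrigat \cite{HN}. Measuring a potential by its size on boxes allowed by the uncertainty principle is an idea of Fefferman and Phong \cite{F}.
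\end{remark}

\section{Sufficient condition}\label{sec-suff}

We prove Theorem~\ref{thm-suff} in this section. For $\lambda\ge1$, we set
\[
P=-\Delta-\lambda^2,\qquad V=\lambda b,\qquad \tau_\beta=\lambda^{-2/(\beta+2)}.
\]
Norms without subscript are $L^2$ norms. The first of the two results below rests on the theorem of Borichev and Tomilov \cite{BT}. The second one is needed only for Theorem~\ref{thm-suff}(3).

\begin{theorem}[{\cite[Proposition 2.4]{AL}}]\label{thm-res}
Let $\alpha>0$. The equation \eqref{eq-wave} is stable at rate $t^{-\alpha}$ if and only if there is $C>0$ such that $\|u\|\le C\lambda^{1/\alpha-1}\|(P+iV)u\|$ for all large $\lambda$ and all $u\in H^2(\T^d)$.
\end{theorem}

\begin{theorem}[\cite{Kom,AM}]\label{thm-obs}
For every nonempty open set $\omega\subset\T^d$, there is $C>0$ such that $\|u\|^2\le C\int_0^1\|e^{-it\Delta}u\|_{L^2(\omega)}^2\diff t$ for all $u\in L^2(\T^d)$.
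\end{theorem}

Until Section~\ref{sec-end} we work on $\R^d$. We fix a nonnegative $b\in C^\beta(\R^d)$, and we say that we are in the \emph{analytic case} when $b$ is real-analytic and $2\pi\Z^d$-periodic. We consider $u\in H^2(\R^d)$ and $\delta$ such that
\begin{equation}\label{eq-quasi}
\|u\|=1,\qquad\|(P+iV)u\|\le\delta,\qquad\lambda^{-1}\le\delta\le\lambda.
\end{equation}
The parameter $\lambda$ is always large. Implicit constants may depend on $b$ and on fixed parameters, but not on $\lambda$, $u$, $\delta$ or the time scales. The imaginary part of $\jap{(P+iV)u,u}$ gives the first of the following bounds, which implies the others:
\begin{equation}\label{eq-apriori}
\int V|u|^2\le\delta,\qquad\int\frac{|Pu|^2}{V+\delta}\le4\delta,\qquad\|Pu\|^2\lesssim\lambda\delta.
\end{equation}
We set
\[
U(t)=e^{itP}u,\qquad\varphi(t)=\|U(t)-u\|,\qquad D(\tau)=1+\sup_{0<t\le\tau}\frac{\varphi(t)^2}{\delta t}.
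\]
The function $D$ is nondecreasing. From $\varphi(t)\le t\|Pu\|$ and $\varphi(kt)\le k\varphi(t)$ we get
\begin{equation}\label{eq-trivial}
D(\tau)\lesssim1+\lambda\tau,\qquad D(k\tau)\le kD(\tau)\quad\text{for all integers }k\ge1.
\end{equation}
The absence of reflection takes the following form.

\begin{prop}\label{prop-free}
For every $\varepsilon>0$, we have $D(\tau_\beta)\lesssim\lambda^\varepsilon$. In the analytic case, $D(\lambda^{-\sigma}\tau_\beta)\lesssim1$ for every $\sigma\in(0,1)$.
\end{prop}

We use coherent states, for which we refer to \cite[Chapters 3 and 11]{G}. For $z=(x,\xi)\in\R^{2d}$, let
\[
M_zv(y)=e^{i\xi\cdot y}v(y-x),\qquad\Phi_tz=(x+2t\xi,\xi),\qquad\mathrm dz=(2\pi)^{-d}\diff x\diff\xi.
\]
The operators $e^{it\Delta}M_z$ and $M_{\Phi_tz}e^{it\Delta}$ differ by a constant factor of modulus one. For $\Re a>0$, let $g_a$ be the function of norm one whose Fourier transform is a positive multiple of $e^{-a|\eta|^2}$. We set $\Tc_av(z)=\jap{v,M_zg_a}$ and $\Tc=\Tc_1$. Since $e^{it\Delta}g_a=g_{a+it}$,
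\begin{equation}\label{eq-transport}
|\Tc_a(e^{itP}v)(z)|=|\Tc_{a+it}v(\Phi_tz)|.
\end{equation}
For $h\ge0$, Plancherel's theorem in $\xi$ gives
\begin{equation}\label{eq-plancherel}
\int h(x)|\jap{v,M_z\psi}|^2\diff z=\iint h(x)|v(y)|^2|\psi(y-x)|^2\diff x\diff y.
\end{equation}
In particular $\Tc_a$ is an isometry. If $v\in\Sc'$ and $\psi\in\Sc$, then $\Tc v$ has polynomial growth, $\Tc\psi$ is a Schwartz function, and
\begin{equation}\label{eq-inversion}
\jap{v,\psi}=\int\Tc v\,\overline{\Tc\psi}\diff z.
\end{equation}

\subsection{An uncertainty principle at $d+1$ times}

\begin{theorem}\label{thm-up}
Let $t_0,\dots,t_d$ be distinct real numbers, let $p_0,\dots,p_d$ be nonzero real polynomials on $\R^d$, and let $v\in\Sc'(\R^d)$. If $\Supp(e^{it_j\Delta}v)\subset\{p_j=0\}$ for every $j$, then $v=0$.
\end{theorem}

A tensor product of one-dimensional fundamental solutions that focus at different times shows that $d$ times are not enough. We need the following property of localizations at infinity \cite[Theorem 10.2.8]{H2}: if $p$ is a polynomial, $|y_R|\to\infty$, $y_R/|y_R|\to\theta$, and positive multiples of $p(\cdot+y_R)$ converge to a nonzero polynomial $\tilde p$, then $\theta\cdot\nabla\tilde p=0$.

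\begin{proof}
\step1{An extremal counterexample}
A tempered distribution has finite order. After raising $p_j$ to a power, we may thus assume that $p_je^{it_j\Delta}v=0$ \cite[Theorem 2.3.3]{H1}. For a polynomial $p$, let $\Lambda(p)=\{\theta\in\R^d:\theta\cdot\nabla p=0\}$. Suppose that there are families $(v,p_0,\dots,p_d)$ of nonzero elements with $p_je^{it_j\Delta}v=0$ for all $j$. Choose one that maximizes $\sum_j\dim\Lambda(p_j)$, and write $\Lambda_j=\Lambda(p_j)$.

One of the $d+1$ inclusions $\R^d\supset\Lambda_0\supset\Lambda_0\cap\Lambda_1\supset\dots\supset\bigcap_j\Lambda_j$ is an equality. After relabelling and a translation in time, we may therefore assume that
\begin{equation}\label{eq-incl}
\Lambda_1\cap\dots\cap\Lambda_d\subset\Lambda_0,\qquad t_0=0.
\end{equation}
Let $\Zc$ be the linear space of the $(x,\xi)$ such that $x+2t_j\xi\in\Lambda_j$ for all $j$.

\step2{Decay away from $\Zc$}
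Fix $k\geq0$ with $|\Tc v(z)|\lesssim\jap z^k$. We claim that, for every $n\geq0$,
\begin{equation}\label{eq-decay}
|\Tc v(z)|\le C_n\jap z^k(1+\dist(z,\Zc))^{-n}.
\end{equation}
Assume that this fails for some $n$, and let $h_R(z)=\jap z^{-k}\min(1+\dist(z,\Zc),R)^n$. The supremum of $h_R|\Tc v|$ is finite and tends to infinity with $R$. Pick $z_R$ where at least half of it is reached. Then $\dist(z_R,\Zc)\to\infty$. Moreover $h_R(z_R)\lesssim\jap z^{k+n}h_R(z_R+z)$ uniformly in $R$ and $z$. So $v_R=M_{z_R}^{-1}v/|\Tc v(z_R)|$ satisfies
\[
|\Tc v_R(0)|=1,\qquad|\Tc v_R(z)|\lesssim\jap z^{k+n}.
\]
By \eqref{eq-inversion}, a subsequence of $v_R$ converges in $\Sc'$ to some $\tilde v\ne0$.

Write $z_R=(x_R,\xi_R)$, and let $y_{j,R}$ be the orthogonal projection of $x_R+2t_j\xi_R$ onto $\Lambda_j^\perp$. The polynomial $p_j(\cdot+y_{j,R})$ annihilates $e^{it_j\Delta}v_R$. Once normalized, it converges along a subsequence to some $\tilde p_j\ne0$, with $\tilde p_je^{it_j\Delta}\tilde v=0$ and $\Lambda(\tilde p_j)\supset\Lambda_j$. Now $\sum_j|y_{j,R}|$ is comparable to $\dist(z_R,\Zc)$. Hence, for some $j$ and a further subsequence, $|y_{j,R}|\to\infty$ and $y_{j,R}/|y_{j,R}|\to\theta\in\Lambda_j^\perp$. Then $\theta\in\Lambda(\tilde p_j)$, which contradicts the maximality in Step 1.

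\step3{Conclusion}
Write $x=(x',x'')$ and $\xi=(\xi',\xi'')$ in $\Lambda_0^\perp\times\Lambda_0$. The polynomial $p_0$ depends only on $x'$. If $(0,\xi)\in\Zc$, then $\xi'=0$ by \eqref{eq-incl}. By linear algebra, $|\xi'|\lesssim|x|+\dist(z,\Zc)$ for all $z$, and \eqref{eq-decay} gives $|\Tc v(z)|\le C_n\jap z^k\jap x^n\jap{\xi'}^{-n}$.

Let $v_\psi\in\Sc'(\Lambda_0^\perp)$ be obtained by pairing $v$ with $\psi\in\Sc(\Lambda_0)$ in the variable $x''$. By \eqref{eq-inversion} in that variable, $|\Tc v_\psi(x',\xi')|\lesssim\jap{x'}^{k+n}\jap{\xi'}^{k-n}$. For $n>k+d$, the inversion formula then represents $v_\psi$ as a continuous function. Since $p_0v_\psi=0$, it vanishes. As $\psi$ is arbitrary, $v=0$, a contradiction.
\end{proof}

We use a dual and uniform version of this theorem. Let $\mathcal P$ be the compact set of real polynomials of degree less than $\beta$ such that $1/2\le\sup_y\jap y^{-\beta}|p(y)|\le2$. We write $\|\psi\|_{(k)}^2=\int\jap z^k|\Tc\psi|^2\diff z$.

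\begin{lemma}\label{lem-approx}
Let $K,k,\kappa>0$. There are $c_0>0$ and a finite set $\Psi\subset C_c^\infty(\R^d)$ with the following property. For all $t_0,\dots,t_d\in[0,1]$ at mutual distance at least $1/K$ and all $p_0,\dots,p_d\in\mathcal P$, there are $\psi_0,\dots,\psi_d\in\Psi$ such that
\[
|p_j|>2c_0\ \text{ on }\Supp\psi_j,\qquad\Big\|g_1-\sum_je^{-it_j\Delta}\psi_j\Big\|_{(k)}<\kappa.
\]
\end{lemma}

\begin{proof}
Fix the times and the polynomials. By Theorem~\ref{thm-up} and the Hahn--Banach theorem, $\sum_je^{-it_j\Delta}C_c^\infty(\{p_j\ne0\})$ is dense in $\Sc$. This provides functions $\psi_j$ and a constant $c_0$. They remain valid for nearby times and polynomials, and we conclude by compactness.
\end{proof}

\subsection{Mass carried by repeatedly damped trajectories}
We measure $V$ at the scale $\sqrt\tau$ by
\[
\rho_\tau(x)=\sup_{y\in\R^d}\jap y^{-\beta}V(x+\sqrt\tau y).
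\]
The definition implies
\begin{equation}\label{eq-rho}
\rho_\tau(x+\sqrt\tau y)\lesssim\jap y^\beta\rho_\tau(x),\qquad\rho_T\le(T/\tau)^{\beta/2}\rho_\tau\quad\text{if }T\ge\tau.
\end{equation}
Along a line, $\rho_\tau$ may be concentrated on a very sparse set. This does not happen in the analytic case.

\begin{lemma}\label{lem-analytic}
In the analytic case, for every $M\ge1$ there is $C_M$ such that, for all $\lambda,\tau,x,\xi$ and all intervals $I\subset J$ with $|J|\le M|I|$,
\[
\sup_{t\in J}\rho_\tau(x+2t\xi)\le\frac{C_M}{|I|}\int_I\rho_\tau(x+2t\xi)\diff t.
\]
\end{lemma}

\begin{proof}
By Frisch's theorem \cite{Fr}, the ring of real-analytic functions on $\T^d\times\T^d$ is Noetherian. So, for some $n\geq1$, the function $b(x+(n+1)y)$ belongs to the ideal generated by $b(x+y),\dots,b(x+ny)$. After a change of variables, this gives $b(x)\le C\sum_{j=1}^nb(x+jy)$ for all $x,y$. The same inequality follows for $\rho_\tau$. Hence $F(t)=\rho_\tau(x+2t\xi)$ satisfies
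\[
F(t)\le C\sum_{j=1}^nF(t+jh),\qquad t,h\in\R.
\]
For $t\in I$, we average over $h$ between $0$ and $\pm|I|/2n$, the sign pointing to the farther end of $I$. This gives $\sup_IF\lesssim|I|^{-1}\int_IF$. Next, the choice $h=\pm|I|/n$ gives $F\lesssim\sup_IF$ within distance $|I|/n$ of $I$. A number of such enlargements depending only on $M$ and $n$ covers $J$.
\end{proof}

We set $\ell_\lambda=1$ in the analytic case, and $\ell_\lambda=(\log\lambda)^2$ otherwise.

\begin{prop}\label{prop-mass}
Fix $\sigma\in(0,1)$ and $K\ge2d+1$. Let $\lambda^{-1}\le\tau\le\lambda^{-\sigma}\tau_\beta$, and let $I_0,\dots,I_d\subset[0,\tau]$ be intervals of length $\tau/K$ at mutual distance at least $\tau/K$. Set
\[
G_j(z)=\int_{I_j}\rho_\tau(x+2t\xi)\diff t,\qquad G=\min_jG_j,\qquad w=\min(1,G)^l,\qquad l=\lceil2/\sigma\rceil.
\]
Then
\begin{equation}\label{eq-mass}
\int w\,|\Tc_\tau u|^2\diff z\lesssim\ell_\lambda D(\tau)\delta\tau.
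\end{equation}
Moreover, if $N\ge1$, $\tau\le\Re a\le N\tau$ and $|\Im a|\le\Re a$, then
\begin{equation}\label{eq-mass2}
\int_{\{G\ge N^\beta\}}|\Tc_au|^2\diff z\lesssim\ell_\lambda D(\tau)\delta\tau,
\end{equation}
with a constant independent of $N$ and $a$.
\end{prop}

\begin{proof}
\step1{A maximal inequality}
We use the chaining argument of Rademacher and Menshov. Let $c_z(t)=\Tc_\tau(U(t))(z)$, and denote by $c_z[I]$ its increment over an interval $I$. Thus $\int|c_z[I]|^2\diff z=\varphi(|I|)^2$. Let $\mathcal D_n$ be the partition of $[0,\tau]$ into $2^n$ equal intervals, and let $n_1\lesssim\log\lambda$ be the first integer with $2^{-n_1}\tau\le1/\lambda$. Then
\[
\sup_{t\in[0,\tau]}|c_z(t)-c_z(0)|\le\sum_{n=0}^{n_1}\Big(\sum_{I\in\mathcal D_n}|c_z[I]|^2\Big)^{1/2}+\Big(\frac1\lambda\int_0^\tau|c_z'|^2\diff t\Big)^{1/2}.
\]
We take the $L^2$ norm in $z$ and use \eqref{eq-apriori} for the last term:
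\begin{equation}\label{eq-max}
\int\sup_{t\in[0,\tau]}|\Tc_\tau(U(t)-u)|^2\diff z\lesssim(\log\lambda)^2D(\tau)\delta\tau.
\end{equation}

\step2{Rescaling}
In the rest of the proof, we take $\sqrt\tau$ as unit of length and $\tau$ as unit of time, and we keep $\|u\|=1$. The potential becomes $\tau V(\sqrt\tau\,\cdot)$. We still call it $V$, and we write $\rho$ for the associated function $\rho_1$. The values of $G_j$ are unchanged, and now $\int V|u|^2\le\delta\tau$. Let $\mu=\tau/\tau_\beta\le\lambda^{-\sigma}$. Since $\lambda\tau^{1+\beta/2}=\mu^{1+\beta/2}$, the function $y\mapsto V(x+y)$ differs from its Taylor polynomial of degree less than $\beta$ by at most $C\mu^{1+\beta/2}|y|^\beta$. Therefore, if $\rho(x)\ge\mu$, there is $p_x\in\mathcal P$ such that
\begin{equation}\label{eq-taylor}
\Big|\frac{V(x+y)}{\rho(x)}-p_x(y)\Big|\le C\lambda^{-\sigma\beta/2}|y|^\beta.
\end{equation}
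By \eqref{eq-rho}, $G(z')\lesssim\jap{z-z'}^\beta G(z)$. Let $k=l\beta+2d+1$ and $Hv=\jap\cdot^{-k}*|\Tc v|^2$. Then
\begin{equation}\label{eq-H}
\int w\,Hu\diff z\le C_*\int w\,|\Tc u|^2\diff z,\qquad|\jap{v,M_z\psi}|^2\le\|\psi\|_{(k)}^2\,Hv(z),
\end{equation}
where $C_*$ depends only on $d,l,\beta$. The second inequality follows from \eqref{eq-inversion} and Cauchy--Schwarz. We take $\Psi$ and $c_0$ from Lemma~\ref{lem-approx}, with $\kappa^2=1/(4C_*)$.

\step3{A pointwise inequality}
Let $\Psi(x)$ be the set of $\psi\in\Psi$ such that $V(x+\cdot)\ge c_0\rho(x)$ on $\Supp\psi$, and let
\[
S(z)=\rho(x)\sum_{\psi\in\Psi(x)}|\jap{u,M_z\psi}|^2.
\]
By \eqref{eq-plancherel}, $\int S\diff z\lesssim\int V|u|^2\le\delta\tau$.

Fix $z$, and let $t_j\in I_j$ be times such that the points $x_j=x+2t_j\xi$ satisfy $\rho(x_j)\ge\mu$. Lemma~\ref{lem-approx}, applied to the polynomials $p_{x_j}$, provides functions $\psi_j$. They belong to $\Psi(x_j)$ by \eqref{eq-taylor}, as $\lambda$ is large and $\Psi$ is a fixed finite set. We also have
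\[
|\jap{u,M_ze^{-it_j\Delta}\psi_j}|\le|\jap{u-U(t_j),M_ze^{-it_j\Delta}\psi_j}|+|\jap{u,M_{\Phi_{t_j}z}\psi_j}|.
\]
We insert the decomposition of $g_1$ in $\Tc u(z)=\jap{u,M_zg_1}$ and use \eqref{eq-H}. This yields
\begin{equation}\label{eq-pointwise}
|\Tc u(z)|^2\le2\kappa^2Hu(z)+C\sum_{j=0}^d\Big(H(U(t_j)-u)(z)+\frac{S(\Phi_{t_j}z)}{\rho(x+2t_j\xi)}\Big).
\end{equation}

\step4{Proof of \eqref{eq-mass}}
Where $G<2\mu$, we have $w\lesssim\lambda^{-2}\le\delta\tau$, so this region contributes $O(\delta\tau)$. Assume that $G(z)\ge2\mu$. The set $\{t\in I_j:\rho(x+2t\xi)\ge\mu\}$ then carries at least half of the integral $G_j(z)$. Let $\nu_{j,z}$ be the probability measure on this set proportional to $\rho(x+2t\xi)\diff t$. Its density is at most $2\rho(x+2t\xi)/G_j(z)$. We average \eqref{eq-pointwise} against $\bigotimes_j\nu_{j,z}$, multiply by $w(z)\le\min(1,G_j(z))$ and integrate in $z$. Since $\Phi_t$ preserves $\mathrm dz$,
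\[
\int w|\Tc u|^2\diff z\le\frac12\int w|\Tc u|^2\diff z+C\delta\tau+C\sum_j\int_{\{G\ge2\mu\}}\int H(U(t)-u)(z)\diff\nu_{j,z}(t)\diff z.
\]
In general, the last term is controlled by \eqref{eq-max}. In the analytic case, the densities of the $\nu_{j,z}$ are uniformly bounded by Lemma~\ref{lem-analytic}, so this term is at most $C\sup_{t\in[0,1]}\|U(t)-u\|^2\le CD(\tau)\delta\tau$. The left-hand side is finite because $w\le1$, and \eqref{eq-mass} follows.

\step5{Proof of \eqref{eq-mass2}}
In the present units $1\le\Re a\le N$. Bounding the overlap of two Gaussians first in space, then in frequency, we get $|\jap{M_{z'}g_1,M_zg_a}|\le e^{-c|z-z'|^2/N}$ with an absolute constant $c>0$. Let $Z=\{G\ge N^\beta\}$, and let $Z'$ be its $N$-neighbourhood. For $z\in Z$ and all $z'$,
\[
w(z')\gtrsim\min\big(1,N/\jap{z-z'}\big)^{l\beta}.
\]
Write $u=u_1+u_2$ with $u_1=\Tc^*(\mathbf 1_{Z'}\Tc u)$. As $w\gtrsim1$ on $Z'$, we have $\|\Tc_au_1\|^2\lesssim\int w|\Tc u|^2\diff z$. For $z\in Z$,
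\[
|\Tc_au_2(z)|\le\int_{|z-z'|\ge N}e^{-c|z-z'|^2/N}|\Tc u(z')|\diff z'\lesssim\int e^{-c|z-z'|}\jap{z-z'}^{l\beta/2}\big(w^{1/2}|\Tc u|\big)(z')\diff z'.
\]
Young's inequality and \eqref{eq-mass} complete the proof.
\end{proof}

\subsection{Induction on time scales}

\begin{proof}[Proof of Proposition~\ref{prop-free}]
\step1{Weakly damped times}
Fix $\sigma\in(0,1)$. We estimate $\varphi(T)$ for $T\le\lambda^{-\sigma}\tau_\beta$, with the help of a parameter $N\ge1$ chosen below. If $T\le N/\lambda$ or $\delta T\ge1$, then $\varphi(T)^2\lesssim N\delta T$, by \eqref{eq-trivial} or because $\varphi\le2$. So we assume that $T\ge N/\lambda$ and $\delta T\le1$.

Let $c_z(t)=\Tc_T(U(t))(z)$, so that $\varphi(T)^2=\int|c_z(T)-c_z(0)|^2\diff z$, and let
\[
F_z(t)=\rho_T(x+2t\xi),\qquad e(z)=\int_0^T\frac{|c_z'(t)|^2}{F_z(t)+\delta}\diff t.
\]
By \eqref{eq-transport}, $|c_z'(t)|=|\Tc_{T+it}(Pu)(\Phi_tz)|$. Moreover $V(y)+\delta\le\jap{(y-x)/\sqrt T}^\beta(\rho_T(x)+\delta)$, and $|g_{T+it}|^2$ is a Gaussian density of width comparable to $\sqrt T$ for $t\in[0,T]$. Hence \eqref{eq-plancherel} and \eqref{eq-apriori} give
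\begin{equation}\label{eq-e}
\int e(z)\diff z\lesssim T\int\frac{|Pu|^2}{V+\delta}\lesssim\delta T.
\end{equation}
By Cauchy--Schwarz, for every measurable $J\subset[0,T]$,
\begin{equation}\label{eq-weak}
\Big(\int_J|c_z'|\diff t\Big)^2\le\Big(1+\int_JF_z\diff t\Big)e(z).
\end{equation}

\step2{The analytic case}
Take $\tau=T/N$, $K=2d+1$ and $I_j=[2j\tau/K,(2j+1)\tau/K]$ in Proposition~\ref{prop-mass}. By \eqref{eq-rho} and Lemma~\ref{lem-analytic}, there is $A_N$ such that $\int_0^TF_z\ge A_N$ implies both $G(z)\ge N^\beta$ and $G(\Phi_Tz)\ge N^\beta$. For these $z$, we write
\[
|c_z(T)-c_z(0)|\le|\Tc_{T+iT}u(\Phi_Tz)|+|\Tc_Tu(z)|
\]
and use \eqref{eq-mass2}. For the other $z$, we use \eqref{eq-weak} and \eqref{eq-e}. We obtain
\[
\frac{\varphi(T)^2}{\delta T}\le C(1+A_N)+\frac{C_1}ND(T/N),
\]
where $C_1$ does not depend on $N$. We fix $N\ge2C_1$ and take the supremum over $T$. Since $D$ is finite, $D(\lambda^{-\sigma}\tau_\beta)\lesssim1$.

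\step3{A tree of intervals in the general case}
Fix an integer $K\ge2d+1$ with $K^\sigma\ge2d$. Let $N=K^{n_1}$ be the largest power of $K$ not exceeding $\lambda^\sigma$, and let $n_0=\lceil\sigma n_1\rceil$. The intervals of generation $n$ are the $K^n$ equal pieces of $[0,T]$, and those of generation $n_1$ are called \emph{leaves}. Given $z$, we call an interval $I$ of this tree
\begin{itemize}
\item \emph{heavy} if $\int_IF_z\diff t\ge N^{2\beta}$,
\item \emph{rich} if its generation lies in $[n_0,n_1)$ and at least $2d+1$ of its $K$ children are heavy.
\end{itemize}

Let $I=[t_I,t_I+|I|]$ be rich for $z$. Among its heavy children, $d+1$ are pairwise non-adjacent. We translate them by $-t_I$ and use them in Proposition~\ref{prop-mass}, with $\tau=|I|$. By \eqref{eq-rho}, $G(\Phi_{t_I}z)\ge N^{-\beta/2}N^{2\beta}\ge N^\beta$. There are at most $K^{d+1}$ choices of children, so \eqref{eq-transport} and \eqref{eq-mass2} with $a=T+it_I$ give
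\begin{equation}\label{eq-rich}
\int_{\{z\,:\,I\text{ is rich}\}}|c_z(t_I)|^2\diff z\lesssim(\log\lambda)^2D(|I|)\,\delta|I|.
\end{equation}
On the other hand, the parent of a heavy interval is heavy. The number of heavy leaves that lie in no rich interval is therefore at most
\begin{equation}\label{eq-count}
K^{n_0}(2d)^{n_1-n_0}\le KN^{2\sigma}.
\end{equation}

\step4{The recursive inequality}
Let $t_-$ and $t_+$ be the first and last points of the union of the rich intervals. Then
\[
|c_z(T)-c_z(0)|\le|c_z(t_-)|+|c_z(t_+)|+\sum_{\text{leaves }I\not\subset[t_-,t_+]}|c_z[I]|.
\]
If there is no rich interval, we keep only the sum, taken over all leaves. Each of $|c_z(t_\pm)|$ is at most $|c_z(t_I)|+|c_z[I]|$ for some rich $I$. In the sum, we treat the union of the non-heavy leaves by \eqref{eq-weak}, and the heavy leaves by Cauchy--Schwarz and \eqref{eq-count}. Thus
\[
|c_z(T)-c_z(0)|^2\lesssim N^{2\beta+1}e(z)+N^{2\sigma}\sum_{\text{leaves }I}|c_z[I]|^2+\sum_{I\text{ rich}}\big(|c_z(t_I)|^2+|c_z[I]|^2\big).
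\]
We integrate in $z$, using \eqref{eq-e}, \eqref{eq-rich} and $\int|c_z[I]|^2\diff z\le D(|I|)\delta|I|$. There are $O(\log\lambda)$ generations, each of total length $T$, and rich intervals have length at most $T/N^\sigma$. Consequently
\[
\frac{\varphi(T)^2}{\delta T}\lesssim N^{2\beta+1}+N^{2\sigma}D(T/N)+(\log\lambda)^3D(T/N^\sigma).
\]
This also holds for the values of $T$ set aside in Step 1. The right-hand side is nondecreasing in $T$, so it bounds $D(T)$ as well.

\step5{Conclusion}
Let $Q$ be the supremum of $D(T)\max(1,\lambda T)^{-3\sigma}$ over $T\le\lambda^{-\sigma}\tau_\beta$. It is finite by \eqref{eq-trivial}. Using \eqref{eq-trivial} for $T\le N/\lambda$ and Step 4 for $T\ge N/\lambda$, we get
\[
Q\le CN^{2\beta+1}+C\big(N^{-\sigma}+(\log\lambda)^3N^{-3\sigma^2}\big)Q.
\]
Since $N$ is comparable to $\lambda^\sigma$, the coefficient of $Q$ on the right tends to zero. Hence $D(\lambda^{-\sigma}\tau_\beta)\lesssim\lambda^{(2\beta+4)\sigma}$, and $D(\tau_\beta)\lesssim\lambda^{(2\beta+5)\sigma}$ by \eqref{eq-trivial}. It remains to take $\sigma$ small.
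\end{proof}

\subsection{Resolvent estimates}\label{sec-end}

\begin{prop}\label{prop-res}
Let $0<m<\beta$, and let $b\in C^\beta(\R^d)$ be nonnegative and $cr^m$-thick along lines. For every $\varepsilon>0$, all large $\lambda$ and all $u\in H^2(\R^d)$,
\[
\|u\|\lesssim\lambda^{\varepsilon-2/(m+2)}\|(P+iV)u\|.
\]
In the analytic case, this holds with $\varepsilon=0$.
\end{prop}

\begin{proof}
We may assume that $\varepsilon$ is small and that \eqref{eq-quasi} holds with $\delta=\max(\|(P+iV)u\|,\lambda^{-1})$. Let $\tau=\lambda^{-2/(m+2)}$. As $m<\beta$, we have $\tau=\lambda^{-\sigma}\tau_\beta$ with $\sigma\in(0,1)$. We apply Proposition~\ref{prop-mass} with $K=2d+1$ and $I_j=[2j\tau/K,(2j+1)\tau/K]$.

If $|\xi|\ge\lambda/2$, the segment $\{x+2t\xi:t\in I_j\}$ has length at least $\lambda\tau/K$, which tends to infinity. Moreover, $\rho_\tau(x)$ is at least $2^{-\beta/2}$ times the mean of $V$ on $B(x,\sqrt\tau)$. The thickness of $b$ at the scale $r=\sqrt\tau$ thus gives $G_j(z)\gtrsim\lambda\tau^{1+m/2}=1$. So $w\gtrsim1$ on $\{|\xi|\ge\lambda/2\}$.

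Since $\|Pu\|\lesssim\lambda$, the mass of $|\hat u|^2$ in $B(0,3\lambda/4)$ is $O(\lambda^{-2})$. The marginal of $|\Tc_\tau u|^2$ in $\xi$ is the convolution of $|\hat u|^2$ with a Gaussian of width $\tau^{-1/2}=o(\lambda)$. Its mass on $\{|\xi|\le\lambda/2\}$ is therefore $o(1)$, and \eqref{eq-mass} gives $1\lesssim\ell_\lambda D(\tau)\delta\tau$. By Proposition~\ref{prop-free}, $\delta\gtrsim\lambda^{-\varepsilon}/\tau$, with $\varepsilon=0$ in the analytic case. This exceeds $\lambda^{-1}$, so $\delta=\|(P+iV)u\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-suff}]
Let $u\in H^2(\T^d)$ have norm one. Fix a nonzero $\chi\in\Sc(\R^d)$ with $\hat\chi$ compactly supported, and let $u_R$ be the function $\chi(x/R)u(x)$, normalized in $L^2(\R^d)$. For large $R$, the Fourier transform of $u_R$ is a sum of disjoint bumps, of width $O(1/R)$, centred on $\Z^d$. Hence, for fixed $\lambda$ and $t$, as $R\to\infty$,
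\[
\|(P+iV)u_R\|_{L^2(\R^d)}\to\|(P+iV)u\|_{L^2(\T^d)},\qquad\|(e^{itP}-1)u_R\|_{L^2(\R^d)}\to\|(e^{itP}-1)u\|_{L^2(\T^d)}.
\]
So Propositions~\ref{prop-free} and~\ref{prop-res} also hold on $\T^d$. Since $1/\alpha-1=-2/(m+2)$ for $\alpha=1+2/m$, points (1) and (2) follow from Theorem~\ref{thm-res}.

For point (3), let $\delta=\max(\|(P+iV)u\|,\lambda^{-1})$, which we may assume to be at most $\lambda$. Let $\omega$ be a ball on which $b$ has a positive lower bound. Proposition~\ref{prop-free} and \eqref{eq-trivial} give $D(1)\lesssim\lambda^\varepsilon/\tau_\beta$. By Theorem~\ref{thm-obs} and \eqref{eq-apriori},
\[
1\lesssim\sup_{t\in[0,1]}\varphi(t)^2+\|u\|_{L^2(\omega)}^2\lesssim\lambda^{\varepsilon+2/(\beta+2)}\delta.
\]
For small $\varepsilon$ this forces $\delta>\lambda^{-1}$, and so $1\lesssim\lambda^{\varepsilon+2/(\beta+2)}\|(P+iV)u\|$. Theorem~\ref{thm-res} gives the claimed exponent.
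\end{proof}

\section{Necessary condition}
We now test the resolvent estimate on a beam that follows an undamped geodesic. This is the standard quasimode construction, as in \cite{LL}.

\begin{proof}[Proof of Theorem~\ref{thm-nec}]
\step1{Choice of a closed geodesic}
The closed set $\{x:\ord_xb\ge m\}$ contains a geodesic, hence also its closure, which is a translate of a subtorus of positive dimension. It therefore contains a closed geodesic $\Gamma=x_0+\R k$, with $k\in\Z^d\setminus\{0\}$. By Taylor's formula, $b(x)\lesssim\dist(x,\Gamma)^m$.

\step2{Choice of test functions}
Let $\chi\in C_c^\infty((-1,1))$ be equal to $1$ near $0$. For a large integer $n$, set
\[
\lambda=n|k|,\qquad r=\lambda^{-1/(m+2)},\qquad u(x)=e^{ink\cdot x}\chi\big(\dist(x,\Gamma)/r\big).
\]
The last factor is smooth and constant in the direction $k$, so $\|Pu\|\lesssim r^{-2}\|u\|$. We also have $\|Vu\|\lesssim\lambda r^m\|u\|=r^{-2}\|u\|$.

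\step3{Conclusion}
If \eqref{eq-wave} is stable at rate $t^{-\alpha}$, Theorem~\ref{thm-res} gives $1\lesssim\lambda^{1/\alpha-1+2/(m+2)}$ for all large $n$. Hence $\alpha\le1+2/m$.
\end{proof}

\section{Examples of thick dampings}

\subsection{Thickness and order of vanishing}

\begin{prop}\label{prop-order}
Let $b\in C^\infty(\T^d)$ be a damping and let $m\ge0$ be an integer. Then $m(b)\le m$ if and only if $b$ is $cr^m$-thick along lines for some $c,r_0>0$.
\end{prop}

\begin{proof}
Let $\Theta=\sum_{|\nu|\le m}|\partial^\nu b|$. By Taylor's formula and the equivalence of norms on polynomials of degree at most $m$, the mean of $b$ on $B(x,r)$ is at least $cr^m\Theta(x)-Cr^{m+1}$ for $r\le1$. If $m(b)\le m$, every geodesic meets $\{\Theta>0\}$. The open sets
\[
\Big\{(x,\theta):\int_{-L}^L\Theta(x+s\theta)\diff s>\frac1L\Big\},\qquad L\ge1,
\]
are increasing and cover the compact set $\T^d\times\mathbb S^{d-1}$, so one of them is the whole set. This gives the thickness for small $r$. Conversely, if $m(b)>m$, then $b=O(r^{m+1})$ within distance $r$ of some geodesic.
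\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
If $m(b)=0$, the decay is exponential \cite{RT}. If $0<m(b)<\infty$, we combine Proposition~\ref{prop-order}, Theorem~\ref{thm-suff}(1)--(2) and Theorem~\ref{thm-nec}. If $m(b)=\infty$, we let $\beta\to\infty$ in Theorem~\ref{thm-suff}(3) and $m\to\infty$ in Theorem~\ref{thm-nec}. Finally, when $b$ is analytic, $x\mapsto\ord_xb$ is finite and upper semicontinuous, hence bounded on $\T^d$.
\end{proof}

\subsection{Explicit exponents}

\begin{ex}
For $b=\sin^2x_1\sin^2x_2$, the optimal rate is $t^{-2}$ on $\T^2$, where the zeros of order four are isolated. It is $t^{-3/2}$ on $\T^d$ for $d\ge3$, where they contain a geodesic. For $b=\sin^2x_1+\sin^{2k}x_2$ on $\T^3$, the optimal rate is $t^{-2}$ for every $k\ge1$: only the least degenerate transverse direction matters.
\end{ex}

\begin{ex}
Let $h\ge0$ be a smooth function on $\T$ whose zero set is a Smith--Volterra--Cantor set, as in \cite{AK}. This set has no isolated point, so $h$ vanishes on it to infinite order. The damping $h(x_1)+\sin^{2k}x_2$ on $\T^3$ has exponent $1+1/k$, whereas $h(x_1)$ has exponent $1$ on $\T^d$, $d\ge2$. The exponent is also $1$ for a smooth damping equal to $e^{-1/|x_1|}\sin^2(1/x_1)$ near $\{x_1=0\}$, a type of vanishing singled out in \cite{AL}.
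\end{ex}

\appendix

\section{Klein--Gordon equation on the whole space}
Proposition~\ref{prop-res} also applies to the equation
\begin{equation}\label{eq-KG}
\partial_t^2v-\Delta v+v+b(x)\partial_tv=0,\quad(t,x)\in\R_+^*\times\R^d,
\end{equation}
with a damping that need not be periodic. It gives a finite-order counterpart of the exponential decay proved by Burq and Joly \cite{BJ} under geometric control.

\begin{theorem}
Let $0<m<\beta$, and let $b\in C^\beta(\R^d)$ be nonnegative and $cr^m$-thick along lines. For every $0<\alpha<1+2/m$, the solutions of \eqref{eq-KG} satisfy
\[
\|(v,\partial_tv)(t)\|_{H^1\times L^2}\lesssim t^{-\alpha}\|(v,\partial_tv)(0)\|_{H^2\times H^1}.
\]
\end{theorem}

\begin{proof}
Let $\mathcal A$ be the generator of the contraction semigroup on $H^1\times L^2$. By \cite[Theorem 2.4]{BT}, it suffices to show that $\mathcal A-i\lambda$ is invertible for all real $\lambda$, with an inverse of norm $O(|\lambda|^{1/\alpha})$ at infinity. By conjugation we may take $\lambda\geq0$. The system $(\mathcal A-i\lambda)(u,u')=(f,g)$ reads
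\[
(P+1+iV)u=-g-(b+i\lambda)f,\qquad u'=i\lambda u+f.
\]

The operator $P+1+iV$ is invertible for $\lambda=0$. Fix $\lambda>0$. Definition~\ref{def-thick} with $r=r_0$ shows that, for small $c'>0$, the set $\omega=\{b\ge c'\}$ fills a fixed proportion of every ball of radius $L+r_0$. By the Logvinenko--Sereda theorem \cite{Kov}, the norms of $L^2(\R^d)$ and $L^2(\omega)$ are equivalent on functions with spectrum in $B(0,\lambda+1)$. Ellipticity at higher frequencies then gives $\|u\|\le C_\lambda(\|(P+1)u\|+\|u\|_{L^2(\omega)})$. Together with $\int V|u|^2\le\|(P+1+iV)u\|\|u\|$, this bounds $P+1+iV$ from below. Its adjoint is its complex conjugate, so it has an inverse $R$.

For large $\lambda$, Proposition~\ref{prop-res} gives $M:=1+\lambda\|R\|\lesssim\lambda^{\varepsilon+m/(m+2)}$. The real part of $\jap{(P+1+iV)u,u}$ shows that $R\colon L^2\to H^1$ has norm $O(M)$, and by duality so does $R\colon H^{-1}\to L^2$. The identity $\lambda^2Rf=R(1-\Delta+iV)f-f$ then yields $\lambda\|u\|\lesssim M(\|f\|_{H^1}+\|g\|)$ for the solution of the system. The same bound follows for $\|u'\|$, and for $\|u\|_{H^1}$ by taking the real part once more. Hence $\|(\mathcal A-i\lambda)^{-1}\|\lesssim M$, and we take $\varepsilon$ small.
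\end{proof}

\end{document}
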